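\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Qb{\overline{\mathbb Q}}
\def\Gal{\mathrm{Gal}}
\def\Out{\mathrm{Out}}
\def\Aut{\mathrm{Aut}}
\def\Ker{\mathrm{Ker}}
\def\lra{\longrightarrow}

\begin{document}
\title{Kummer theory for pro-$\ell$ paths\\ and Ihara's question at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ihara asked whether the outer Galois action on the pro-$\ell$ fundamental group of
$\P^1\setminus\{0,1,\infty\}$ cuts out the maximal pro-$\ell$ extension of
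$\Q(\mu_{\ell^\infty})$ unramified outside $\ell$. This is known for odd regular primes.
We prove it for $\ell=2$.
We deduce it from a sharper theorem: the Galois group of this extension over $\Q(i)$ acts simply
transitively on the pro-$2$ paths from the tangential base point at $0$ to the point $i$.
The same holds for $\ell=3$ and a primitive cube root of unity.
The main tool is a criterion of Kummer type, valid for every $\ell$, for the transitivity of the
Galois action on pro-$\ell$ paths.
\end{abstract}

\begin{flushleft}
\textbf{MSC} (2020) : 11G32, 14H30 (primary), 11R32, 20E18 (secondary)
\end{flushleft}

\section{Introduction}
Let $\ell$ be a prime, and let $\Pi$ be the pro-$\ell$ fundamental group of
$\P^1_{\Qb}\setminus\{0,1,\infty\}$. It is a free pro-$\ell$ group of rank two, and it carries an
outer Galois action
\[
\rho_\ell:\Gal(\Qb/\Q)\lra\Out(\Pi).
\]
Let $\Omega_\ell$ be the fixed field of $\Ker\,\rho_\ell$, and let $\Lambda_\ell$ be the maximal
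pro-$\ell$ extension of $\Q(\mu_{\ell^\infty})$ unramified outside $\ell$.
Ihara \cite{Ih1} showed that $\Omega_\ell\subset\Lambda_\ell$, and he asked whether
\begin{equation}\label{question}
\Omega_\ell=\Lambda_\ell
\end{equation}
(see \cite{AI}, \cite{Ih2}). Anderson and Ihara \cite{AI} proved that $\Omega_\ell$ is generated by
explicit numbers, the \emph{higher circular $\ell$-units}. Thus \eqref{question} is a non-abelian
statement of Kronecker--Weber type.

Sharifi \cite{Sh} proved that, for an odd regular prime $\ell$, the equality \eqref{question} follows
from the conjecture of Deligne and Ihara on the graded Lie algebra of $\rho_\ell$.
That conjecture was established by Hain and Matsumoto \cite{HaM} and Brown \cite{Br}.
Hence \eqref{question} holds for odd regular primes.
For $\ell=2$, the field $\Lambda_2$ is the compositum of all Galois extensions of $\Q$ of $2$-power degree
in which no odd prime ramifies. Some of its subfields are known to lie in $\Omega_2$.
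Rasmussen \cite{Ra} showed this for the $2$-power torsion fields of the elliptic curves over $\Q$
with good reduction outside $2$; see also \cite{RT} for Jacobians of cyclic covers.
To our knowledge the equality itself has remained open at this prime. Our first result settles it.

\begin{thm}[Theorem \ref{ihara-thm}]\label{intro-1}
$\Omega_2=\Lambda_2$.
\end{thm}

We obtain this from an explicit description of $\Lambda_2$.
Let $M$ be the maximal pro-$\ell$ extension of $\Qb(t)$ unramified outside $0,1,\infty$, taken inside the
field of Puiseux series in $t$. Let $M^0\subset M$ be the subfield of series with \emph{rational}
coefficients. For $\ell=2$ it contains, for example,
\[
t^{1/4},\qquad (1-t)^{1/2},\qquad (1-t^{1/2})^{1/2}.
\]
Starting from small positive $t$, each $f\in M$ continues to a meromorphic function on the upper half plane.
Our second result says that the values of $M^0$ at a single point fill up $\Lambda_\ell$.

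\begin{thm}[Theorems \ref{main-thm} and \ref{value-thm}]\label{intro-2}
Let $(\ell,\zeta)=(2,i)$ or $(3,e^{2\pi i/3})$. Then the prime of $\Q(t)$ given by the minimal polynomial of
$\zeta$ is inert in $M^0$, and
\[
\Lambda_\ell=\{f(\zeta)\mid f\in M^0,\ f\text{ has no pole at }\zeta\}.
\]
Equivalently, $\Gal(\Lambda_\ell/\Q(\zeta))$ acts simply transitively on the set of pro-$\ell$ paths from the
tangential base point $\overrightarrow{01}$ to $\zeta$.
\end{thm}

The theorem also holds at each finite level of the Zassenhaus filtration, and this gives an effective
form of \eqref{question} for $\ell=2,3$ (Theorem \ref{ihara-thm}).
The closest earlier result is Deligne's theorem \cite{De2} on the motivic fundamental group of
$\mathbb G_m\setminus\mu_N$ for $N=3,4$. It may be regarded as a pro-unipotent counterpart of
Theorem \ref{intro-2}. The special role of these two roots of unity, and the idea of reducing modulo the prime
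dividing $N$, both appear there.
Theorem \ref{intro-2} is an integral statement, which concerns every finite $\ell$-cover. Its proof
uses neither motives nor $K$-theory.

The main step works for all primes. It says that classical Kummer theory, which describes the first layer of
$M$, already decides whether a point is inert in the whole tower.

\begin{thm}[Theorem \ref{kummer-thm}]\label{intro-3}
Let $K\subset\Qb$ be a field containing $\mu_\ell$, and containing $\mu_4$ if $\ell=2$.
Let $z\in K\setminus\{0,1\}$.
Then $\Gal(\Qb/K)$ acts transitively on the pro-$\ell$ paths from $\overrightarrow{01}$ to $z$ if and only if
$z$ and $1-z$ are linearly independent in $K^\times/K^{\times\ell}$.
\end{thm}

If the Galois action on $\Pi$ were trivial, this would be the Frattini argument familiar from Hilbert's
irreducibility theorem for infinite extensions (\cite[\S10.6]{Se2}). The action is far from trivial, and a
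path defines only a cocycle with values in $\Pi$.
However, the action moves an element of the group algebra $\F_\ell[[\Pi]]$ by at least \emph{two} steps of the
augmentation filtration, whereas multiplication by the cocycle moves it by one.
On the associated graded algebra the cocycle therefore behaves like a homomorphism, and this gives transitivity.
For the fields $\Q(i)$ and $\Q(\mu_3)$ the relevant Galois group has two generators, as $\Pi$ does.
A dimension count then shows that the action is free.

\medskip

In \S\ref{group-sect} we prove the group-theoretic statements.
In \S\ref{kummer-sect} we prove Theorem \ref{intro-3}, and compare the action on paths to a root of unity with the
action on $\Pi$. Theorems \ref{intro-1} and \ref{intro-2} are proved in \S\ref{ihara-sect}, which ends with
applications to higher circular units and to other curves.

\medskip

\noindent{\bf Notation.}
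We put $q=\ell$ if $\ell$ is odd and $q=4$ if $\ell=2$. Thus $q\geq3$, and $\Lambda_\ell$ is the maximal
pro-$\ell$ extension of $\Q(\mu_q)$ unramified outside $\ell$.
We regard $\Qb$ as a subfield of $\C$, and write $G_K=\Gal(\Qb/K)$.
Homomorphisms, actions and cocycles of profinite groups are continuous, and generators are topological generators.

\section{Cocycles with values in pro-$\ell$ groups}\label{group-sect}

\subsection{The Zassenhaus filtration}\label{zass-sect}
Let $H$ be a finitely generated pro-$\ell$ group, and let $I_H$ be the augmentation ideal of the completed group
algebra $\F_\ell[[H]]$. The \emph{Zassenhaus filtration} of $H$ is
\[
H_{(n)}:=\{h\in H\mid h-1\in I_H^n\},\qquad n\geq1 .
\]
We use the following standard facts (\cite[Chapter 7]{Ko}, \cite[I, \S4]{Se1}).
\begin{itemize}
\item The ideals $I_H^n$ are open and form a basis of neighborhoods of $0$. The $H_{(n)}$ are open normal
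subgroups with trivial intersection, and every homomorphism respects them.
\item $H_{(2)}$ is the Frattini subgroup, and $h\mapsto h-1$ induces $H/H_{(2)}\cong I_H/I_H^2$.
\item If $H$ has $d$ generators, then $\dim I_H^n/I_H^{n+1}\leq d^n$.
\item If $H$ is free with basis $y_1,\dots,y_d$, then $\F_\ell[[H]]$ is the ring of non-commutative power
series in the variables $y_j-1$. In particular $\dim I_H^n/I_H^{n+1}=d^n$.
\item If $H$ is free, then its closed subgroups are free, and every element of $H\setminus H_{(2)}$ is part of a basis.
\end{itemize}

\begin{lem}\label{index-lem}
Let $F$ be a finitely generated pro-$\ell$ group, and $H$ an open normal subgroup such that $F/H$ is cyclic of order $q$.
Then $F_{(qn)}\subset H_{(n)}$ for all $n\geq1$.
\end{lem}
\begin{proof}
Put $A=\F_\ell[[F]]$. The kernel of $A\to\F_\ell[F/H]\cong\F_\ell[T]/(T^q)$ is $I_HA=AI_H$.
Hence $I_F^q\subset I_HA$, and so $I_F^{qn}\subset I_H^nA$.
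Let $g\in F_{(qn)}$. Since $g-1\in I_HA$, we have $g\in H$.
The left $\F_\ell[[H]]$-module $A$ is free on a set of coset representatives containing $1$.
Therefore $g-1\in I_H^nA\cap\F_\ell[[H]]=I_H^n$.
\end{proof}

\begin{lem}\label{comm-lem}
Let $H$ be a free pro-$\ell$ group of finite rank, and let $y\in H\setminus H_{(2)}$ and $h\in H$.
\begin{enumerate}
\item[\rm(1)] If $h$ commutes with $y$, then $h\in y^{\Z_\ell}$.
\item[\rm(2)] Suppose that $hy^uh^{-1}\equiv y$ modulo $H_{(n+1)}$ for some $u\in\Z_\ell$ and $n\geq1$.
Let $\pi:H\to H'$ be a homomorphism to a finitely generated pro-$\ell$ group such that $\pi(y)=1$.
Then $\pi(h)\in H'_{(n)}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The closed subgroup generated by $h$ and $y$ is abelian and free, hence isomorphic to $\Z_\ell$.
Since $y$ is not an $\ell$-th power, it is a generator.

(2) Complete $y$ to a basis of $H$. Apply to the given congruence the endomorphism of $H$ which fixes $y$ and kills the
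other basis elements. This gives $y^u\equiv y$, and hence $hyh^{-1}\equiv y$, modulo $H_{(n+1)}$.
With $Y=y-1$, this means
\[
hY-Yh\in I_H^{n+1}.
\]
Expand $h=1+h_1+h_2+\cdots$ as a non-commutative power series, with $h_k$ homogeneous of degree $k$.
Then $h_kY=Yh_k$ for $k<n$.

We claim that such an $h_k$ is a scalar multiple of $Y^k$. Otherwise, among the monomials $\neq Y^k$ occurring in $h_k$,
choose one, say $m$, which begins with the largest power of $Y$.
The monomial $Ym$ occurs in $h_kY$, so $Ym=m'Y$ for a monomial $m'\neq Y^k$ of $h_k$.
Then $m'$ begins with a larger power of $Y$ than $m$, a contradiction.

Thus $h\equiv1+\sum_{0<k<n}a_kY^k$ modulo $I_H^n$ with $a_k\in\F_\ell$. As $\pi(Y)=0$, we get $\pi(h)-1\in I_{H'}^n$.
\end{proof}

\subsection{A criterion for bijectivity}\label{crit-sect}
Let $G$ be a profinite group acting on a pro-$\ell$ group $F$. We write the action as $g\mapsto{}^\sigma g$.
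A \emph{cocycle} is a map $c:G\to F$ such that $c(\sigma\tau)=c(\sigma)\,{}^\sigma c(\tau)$.

\begin{prop}\label{crit-prop}
Let $F$ be a finitely generated pro-$\ell$ group and $c:G\to F$ a cocycle. Suppose that
\begin{enumerate}
\item[\rm(a)] $G$ acts trivially on $F/F_{(3)}$,
\item[\rm(b)] the composition of $c$ with $F\to F/F_{(2)}$ is surjective.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item[\rm(1)] The map $c$ is surjective.
\item[\rm(2)] Suppose in addition that $F$ is free of rank $d$, and that $G$ is a pro-$\ell$ group with $d$ generators.
Then $c$ is bijective, and $c^{-1}(F_{(n)})=G_{(n)}$ for all $n\geq1$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $A=\F_\ell[[F]]$ and $I=I_F$. The group $G$ acts on $A$ by ring automorphisms.
By (a) we have ${}^\sigma g-g\in I^3$ for $g\in F$. By linearity and continuity, ${}^\sigma a-a\in I^3$ for all $a\in A$.
Applying this to one factor at a time in a product of $n$ elements of $I$, we obtain
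\begin{equation}\label{two-step}
{}^\sigma a-a\in I^{n+2}\qquad(a\in I^n,\ n\geq0).
\end{equation}

Define a second, linear, action of $G$ on $A$ by
\[
\sigma*a:=c(\sigma)\,{}^\sigma a .
\]
It is an action because $c$ is a cocycle. It preserves each $I^n$, and it makes $A$ a module over $\F_\ell[[G]]$.
Let
\[
\theta:\F_\ell[[G]]\lra A,\qquad b\longmapsto b*1 .
\]
Then $\theta(\sigma)=c(\sigma)$ for $\sigma\in G$.
For $a\in I^n$, it follows from \eqref{two-step} that
\begin{equation}\label{one-step}
(\sigma-1)*a=(c(\sigma)-1)a+c(\sigma)({}^\sigma a-a)\equiv(c(\sigma)-1)a\mod I^{n+2}.
\end{equation}
By induction on $n$, this gives
\begin{equation}\label{product}
\theta\big((\sigma_1-1)\cdots(\sigma_n-1)\big)\equiv(c(\sigma_1)-1)\cdots(c(\sigma_n)-1)\mod I^{n+1}
\end{equation}
for all $\sigma_1,\dots,\sigma_n\in G$.
By (b) the elements $c(\sigma)-1$ span $I/I^2$. Hence the right hand sides of \eqref{product} span $I^n/I^{n+1}$.

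We show (1). The left hand side of \eqref{product} is a linear combination of elements of $c(G)$.
So the set $c(G)$ spans $A/I^n$ for every $n$.
Let $N$ be an open normal subgroup of $F$. The group algebra $\F_\ell[F/N]$ is a quotient of $A/I^n$ for large $n$, so it
is spanned by the image of $c(G)$. This image is a subset of the basis $F/N$, and therefore equals $F/N$.
Thus $c(G)$ is dense in $F$. Since it is compact, $c(G)=F$.

We show (2). Put $J=I_G$. By \eqref{one-step} we have $J*I^n\subset I^{n+1}$, and hence $\theta(J^n)\subset I^n$.
By \eqref{product} the induced maps
\[
J^n/J^{n+1}\lra I^n/I^{n+1}\qquad(n\geq0)
\]
are surjective. The source has dimension at most $d^n$ and the target has dimension $d^n$, so they are bijective.
It follows that $\theta^{-1}(I^n)=J^n$ for all $n$. Since $\bigcap_nJ^n=0$, the map $\theta$ is injective, and so is $c$.
Finally $\theta(\sigma-1)=c(\sigma)-1$. Hence $c(\sigma)\in F_{(n)}$ if and only if $\sigma\in G_{(n)}$.
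\end{proof}

\section{Kummer theory for pro-$\ell$ paths}\label{kummer-sect}
In this section $\ell$ is an arbitrary prime.

\subsection{Definition}\label{def-sect}
Let $\mathcal P=\bigcup_{n\geq1}\Qb((t^{1/n}))$ be the field of Puiseux series, which is algebraically closed.
Let $M\subset\mathcal P$ be the maximal pro-$\ell$ extension of $\Qb(t)$ unramified outside $0,1,\infty$. We identify
\[
\Pi=\Gal(M/\Qb(t)).
\]
An element $\sigma\in G_\Q$ acts on $\mathcal P$ through the coefficients, fixing every $t^{1/n}$. We denote this
automorphism again by $\sigma$. It preserves $\Qb(t)$ and the three points $0,1,\infty$, and hence it preserves $M$.
So $G_\Q$ acts on $\Pi$ by ${}^\sigma g=\sigma g\sigma^{-1}$. This action lifts $\rho_\ell$. It is the action attached to
Deligne's tangential base point $\overrightarrow{01}$ (\cite[\S15]{De1}).

Let $\chi:G_\Q\to\Z_\ell^\times$ be the cyclotomic character. We need two classical facts.

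\begin{thm}[Ihara \cite{Ih1}, \cite{Ih2}, {\cite[\S1]{Ih3}}]\label{classical}
\begin{enumerate}
\item[\rm(1)] $\Pi$ is a free pro-$\ell$ group with a basis $x,y$ such that
\[
{}^\sigma x=x^{\chi(\sigma)},\qquad {}^\sigma y=f_\sigma^{-1}y^{\chi(\sigma)}f_\sigma\qquad(\sigma\in G_\Q),
\]
where $f_\sigma$ lies in the closed commutator subgroup of $\Pi$.
\item[\rm(2)] $\Q(\mu_{\ell^\infty})\subset\Omega_\ell\subset\Lambda_\ell$.
\end{enumerate}
\end{thm}

\begin{lem}\label{action-lem}
\begin{enumerate}
\item[\rm(1)] $\Ker\,\rho_\ell$ acts trivially on $\Pi$.
\item[\rm(2)] $G_{\Q(\mu_q)}$ acts trivially on $\Pi/\Pi_{(3)}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is well known. Suppose that $\sigma$ acts by $g\mapsto hgh^{-1}$ with $h\in\Pi$.
Looking at the abelianization, we find $\chi(\sigma)=1$. Then $h$ commutes with $x$, and $f_\sigma h$ commutes with $y$.
By Lemma \ref{comm-lem} (1), $h=x^a$ and $f_\sigma x^a=y^b$ for some $a,b\in\Z_\ell$.
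In the abelianization the last equation gives $a=0$. Hence $h=1$.

(2) Let $\sigma\in G_{\Q(\mu_q)}$, so that $\chi(\sigma)\equiv1$ mod $q$.
For $g\in\Pi$ we have $g^q-1=(g-1)^q\in I_\Pi^3$, because $q\geq3$. Hence $x^{\chi(\sigma)}\equiv x$ and
$y^{\chi(\sigma)}\equiv y$ modulo $\Pi_{(3)}$.
Moreover $f_\sigma-1\in I_\Pi^2$, so that $f_\sigma y-yf_\sigma\in I_\Pi^3$.
Thus $\sigma$ fixes the classes of $x$ and $y$ in $\Pi/\Pi_{(3)}$.
\end{proof}

\begin{defn}
For $z\in\Qb\setminus\{0,1\}$, let $P(z)$ be the set of places of $M$ above the place $t=z$ of $\Qb(t)$.
We call its elements the \emph{pro-$\ell$ paths from $\overrightarrow{01}$ to $z$}.
\end{defn}

A topological path from $\overrightarrow{01}$ to $z$ defines such a place by analytic continuation.
Each $w\in P(z)$ has residue field $\Qb$. We write $f(w)\in\Qb\cup\{\infty\}$ for the value of $f\in M$ at $w$.
Since $M$ is unramified at $t=z$, the group $\Pi$ acts simply transitively on $P(z)$.

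Let $K\subset\Qb$ be a field containing $z$. Then $G_K$ acts on $P(z)$, and
\begin{equation}\label{value}
\sigma(gw)={}^\sigma g\,(\sigma w),\qquad(\sigma f)(\sigma w)=\sigma(f(w))
\end{equation}
for $\sigma\in G_K$, $g\in\Pi$ and $f\in M$. For $w\in P(z)$, define $c_w:G_K\to\Pi$ by
\[
\sigma w=c_w(\sigma)^{-1}w .
\]
By the first formula in \eqref{value}, $c_w$ is a cocycle.

\subsection{Transitivity}

\begin{thm}\label{kummer-thm}
Let $K\subset\Qb$ be a field containing $\mu_q$, and let $z\in K\setminus\{0,1\}$.
Then $G_K$ acts transitively on $P(z)$ if and only if $z$ and $1-z$ are linearly independent in the $\F_\ell$-vector space
$K^\times/K^{\times\ell}$.
\end{thm}
\begin{proof}
The fixed field of $\Pi_{(2)}$ is $\Qb(u,v)$, where $u=t^{1/\ell}$ and $v=(1-t)^{1/\ell}\in1+t\Q[[t]]$.
The map $w\mapsto(u(w),v(w))$ identifies $\Pi_{(2)}\backslash P(z)$ with
\[
\{(\alpha,\beta)\in\Qb^2\mid\alpha^\ell=z,\ \beta^\ell=1-z\}.
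\]
Since $u$ and $v$ have rational coefficients, this identification is $G_K$-equivariant by \eqref{value}.
By Kummer theory, $G_K$ is transitive on this set if and only if $z$ and $1-z$ are independent in $K^\times/K^{\times\ell}$.
This proves that the condition is necessary.

Conversely, suppose that it holds, and fix $w\in P(z)$. Transitivity on $\Pi_{(2)}\backslash P(z)$ says that $c_w$ satisfies
condition (b) of Proposition \ref{crit-prop}. Condition (a) is Lemma \ref{action-lem} (2).
By Proposition \ref{crit-prop} (1) the map $c_w$ is surjective, which means that $G_Kw=P(z)$.
\end{proof}

\subsection{Paths to a root of unity}
The map $t\mapsto t^q$ sends the $q$-th roots of unity to the puncture $1$. This allows one to read off the action on paths
to a root of unity from the action on $\Pi$. The device, and in substance the last assertion of the following proposition, are due to
Anderson and Ihara \cite{AI}. We give a proof which keeps track of the filtration.

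\begin{prop}\label{root-prop}
Let $\zeta$ be a primitive $q$-th root of unity, $w\in P(\zeta)$ and $n\geq1$.
If $\sigma\in G_{\Q(\zeta)}$ acts trivially on $\Pi/\Pi_{(qn+q)}$, then $c_w(\sigma)\in\Pi_{(n)}$.
In particular, $\Ker\,\rho_\ell$ acts trivially on $P(\zeta)$.
\end{prop}
\begin{proof}
Let $M'\subset\mathcal P$ be the maximal pro-$\ell$ extension of $\Qb(t^q)$ unramified outside $t^q=0,1,\infty$, and put
$F=\Gal(M'/\Qb(t^q))$.
The substitution $t^r\mapsto t^{qr}$ $(r\in\Q)$ is an automorphism of $\mathcal P$. It commutes with $G_\Q$ and maps $M$ onto $M'$.
Hence it induces a $G_\Q$-equivariant isomorphism $\Pi\cong F$.

Let $M''\subset\mathcal P$ be the maximal pro-$\ell$ extension of $\Qb(t)$ unramified outside $\{0,\infty\}\cup\mu_q$.
This set of points is stable under $t\mapsto\zeta t$, so $M''$ is Galois over $\Qb(t^q)$. It is pro-$\ell$ over $\Qb(t^q)$, and
unramified outside $t^q=0,1,\infty$. Therefore
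\[
\Qb(t)\subset M\subset M''\subset M'.
\]
Put $H=\Gal(M'/\Qb(t))$, and let $\pi:H\to\Pi$ be the restriction. The group $H$ is free of finite rank and stable under $G_\Q$,
and $F/H$ is cyclic of order $q$. By assumption $\sigma$ acts trivially on $F/F_{(qn+q)}$.
By Lemma \ref{index-lem}, it acts trivially on $H/H_{(n+1)}$.

Extend $w$ to a place $w'$ of $M'$. Its inertia group in $H$ is procyclic, since the residue characteristic is zero.
Let $y'$ be a generator. The element $(t-\zeta)^{1/\ell}\in M''$ generates an extension of $\Qb(t)$ ramified at $\zeta$, so
$y'\notin H_{(2)}$. Since $M$ is unramified at $\zeta$, we have $\pi(y')=1$.

As $\sigma\zeta=\zeta$, there is $h\in H$ such that $\sigma w'=hw'$.
Both ${}^\sigma y'$ and $hy'h^{-1}$ generate the inertia group of this place. Hence, for some $u\in\Z_\ell^\times$,
\[
h(y')^uh^{-1}={}^\sigma y'\equiv y'\mod H_{(n+1)} .
\]
Lemma \ref{comm-lem} (2) now gives $\pi(h)\in\Pi_{(n)}$. Restricting $\sigma w'=hw'$ to $M$, we find
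$c_w(\sigma)=\pi(h)^{-1}$. This proves the first assertion.

If $\sigma\in\Ker\,\rho_\ell$, then $\sigma\zeta=\zeta$, and $\sigma$ acts trivially on $\Pi$ by Lemma \ref{action-lem} (1).
Hence $c_w(\sigma)\in\bigcap_n\Pi_{(n)}=\{1\}$ for every $w$.
\end{proof}

\section{Ihara's question}\label{ihara-sect}
In \S\S\ref{simple-sect}--\ref{value-sect} we assume that
\[
(\ell,q,\zeta)=(2,4,i)\quad\text{or}\quad(3,3,e^{2\pi i/3}),
\]
and we put $K=\Q(\zeta)$ and $G=\Gal(\Lambda_\ell/K)$.

\subsection{Simple transitivity}\label{simple-sect}

\begin{lem}\label{unit-lem}
The elements $\zeta$ and $1-\zeta$ are linearly independent in $K^\times/K^{\times\ell}$, and the pro-$\ell$ group $G$ has two generators.
\end{lem}
\begin{proof}
The ring $\Z[\zeta]$ is a principal ideal domain. Its units are the $\pm\zeta^k$, and $1-\zeta$ generates its only prime above $\ell$.
Since $1-\zeta$ has valuation one there and $\zeta$ is not an $\ell$-th power in $K$, the first assertion follows.

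A cyclic extension of $K$ of degree $\ell$ unramified outside $\ell$ has the form $K(\alpha^{1/\ell})$, where the valuation of $\alpha$
at each prime not dividing $\ell$ is a multiple of $\ell$. Note that $-1\in K^{\times\ell}$.
Hence $\alpha$ is a product of powers of $\zeta$ and $1-\zeta$, up to an $\ell$-th power.
So $\dim\mathrm{Hom}(G,\F_\ell)\leq2$, and $G$ has two generators by the Burnside basis theorem.
\end{proof}

Let $K_n\subset\Lambda_\ell$ be the fixed field of $G_{(n)}$. These are finite extensions of $K$, and their union is $\Lambda_\ell$.

\begin{thm}\label{main-thm}
The actions of $G_K$ on $\Pi$ and on $P(\zeta)$ factor through $G$. The group $G$ acts simply transitively on $P(\zeta)$.
Moreover $\Gal(K_n/K)$ acts simply transitively on $\Pi_{(n)}\backslash P(\zeta)$ for every $n\geq1$.
\end{thm}
\begin{proof}
By Theorem \ref{classical} (2) we have $G_{\Lambda_\ell}\subset\Ker\,\rho_\ell$. The first assertion thus follows from
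Lemma \ref{action-lem} (1) and Proposition \ref{root-prop}.

Each $w\in P(\zeta)$ therefore gives a cocycle $c_w:G\to\Pi$.
It satisfies condition (a) of Proposition \ref{crit-prop} by Lemma \ref{action-lem} (2).
It satisfies condition (b) by Theorem \ref{kummer-thm} and Lemma \ref{unit-lem}.
The group $\Pi$ is free of rank two, and $G$ has two generators.
By Proposition \ref{crit-prop} (2), $c_w$ is bijective and $c_w^{-1}(\Pi_{(n)})=G_{(n)}$.
The former says that $G$ is simply transitive on $P(\zeta)$. The latter says that the stabilizer of the orbit $\Pi_{(n)}w$ is $G_{(n)}$.
\end{proof}

\subsection{The field cut out by the fundamental group}
For $m\geq1$, let $\Omega_\ell(m)$ be the fixed field of the kernel of
\[
G_K\lra\Aut(\Pi/\Pi_{(m)}).
\]
By Lemma \ref{action-lem} (1), it is a finite extension of $K$ contained in $\Omega_\ell$.

\begin{thm}\label{ihara-thm}
Let $\ell=2$ or $3$. For every $n\geq1$,
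\[
\Omega_\ell(2n+1)\subset K_n\subset\Omega_\ell(qn+q),\qquad[K_n:K]=[\Pi:\Pi_{(n)}].
\]
In particular $\Omega_\ell=\Lambda_\ell$.
\end{thm}
\begin{proof}
The formula for the degree is contained in Theorem \ref{main-thm}.

Let $\sigma\in G_K$ fix $\Omega_\ell(qn+q)$. By Proposition \ref{root-prop} it acts trivially on $\Pi_{(n)}\backslash P(\zeta)$.
By Theorem \ref{main-thm} it fixes $K_n$. This proves the second inclusion.
Taking the union over $n$ gives $\Lambda_\ell\subset\Omega_\ell$, and so $\Omega_\ell=\Lambda_\ell$.

For the first inclusion, let $\F_\ell[[G]]$ act on $\F_\ell[[\Pi]]$ through $a\mapsto{}^\sigma a$.
By \eqref{two-step} the ideal $I_G$ maps $I_\Pi^k$ into $I_\Pi^{k+2}$. If $\sigma\in G_{(n)}$ and $g\in\Pi$, then
\[
{}^\sigma g-g=(\sigma-1)\cdot(g-1)\in I_G^n\cdot I_\Pi\subset I_\Pi^{2n+1}.
\]
Hence $G_{(n)}$ acts trivially on $\Pi/\Pi_{(2n+1)}$.
\end{proof}

For $\ell=3$ the last assertion of the theorem was known from \cite{Sh}, \cite{HaM} and \cite{Br}.
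The proof above is independent of these papers.

\subsection{Special values of algebraic functions}\label{value-sect}
Let $M_n\subset M$ be the fixed field of $\Pi_{(n)}$, and let $M_n^0\subset M_n$ be the subfield of series with rational coefficients.
Thus $M^0=\bigcup_nM_n^0$. Let $\Phi(t)\in\Q[t]$ be the minimal polynomial of $\zeta$.

\begin{thm}\label{value-thm}
The prime $\Phi(t)$ of $\Q(t)$ is inert in $M^0$. For every $w\in P(\zeta)$ and $n\geq1$,
\[
K_n=\{f(w)\mid f\in M_n^0,\ f(w)\neq\infty\},\qquad
\Lambda_\ell=\{f(w)\mid f\in M^0,\ f(w)\neq\infty\}.
\]
\end{thm}
\begin{proof}
The coefficients of an algebraic Puiseux series lie in a number field. Hence $M_n/M_n^0$ is a Galois extension with group $G_\Q$.
The prime $\Phi(t)$ is unramified in $M_n$. The places of $M_n^0$ above it correspond to the $G_\Q$-orbits on
\[
\big(\Pi_{(n)}\backslash P(\zeta)\big)\sqcup\big(\Pi_{(n)}\backslash P(\zeta^{-1})\big).
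\]
Complex conjugation exchanges the two parts. So there is a single orbit, by Theorem \ref{main-thm}.
By the same theorem, the decomposition group of $w|_{M_n}$ in $G_\Q$ is $G_{K_n}$.
By \eqref{value} it acts on the residue field $\Qb$ in the natural way. The residue field of $w|_{M_n^0}$ is therefore $K_n$.
It remains to take the union over $n$.
\end{proof}

For example, if $\ell=2$ then $M_2^0=\Q(\sqrt t,\sqrt{1-t})$ and $K_2=\Q(\sqrt i,\sqrt{1-i})$.
Theorem \ref{intro-2} is obtained by taking for $w$ the place given by continuation in the upper half plane.

\subsection{Applications}
We now take $\ell=2$. Let $\mathcal S$ be the smallest collection of finite subsets of $\P^1(\Qb)$ which contains $\{0,1,\infty\}$
and is closed under the following two operations:
\begin{itemize}
\item replace $S$ by its inverse image under $t\mapsto t^2$;
\item replace $S$ by its image under a M\"obius transformation which sends three points of $S$ to $0,1,\infty$.
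\end{itemize}
The \emph{higher circular $2$-units} form the subgroup of $\Qb^\times$ generated by the sets $S\setminus\{0,\infty\}$ with $S\in\mathcal S$.

\begin{cor}
The higher circular $2$-units generate the maximal pro-$2$ extension of $\Q$ unramified outside $2$ and $\infty$.
The image of $\rho_2$ is the free pro-$2$ product of $\Z/2\Z$ and $\Z_2$.
\end{cor}
\begin{proof}
By the main theorem of \cite{AI}, these units generate $\Omega_2$. By a theorem of Markshaitis \cite{Ma}, the group
$\Gal(\Lambda_2/\Q)$ is the free pro-$2$ product of $\Z/2\Z$ and $\Z_2$. Now apply Theorem \ref{ihara-thm}.
\end{proof}

\begin{cor}
Let $k\subset\Lambda_2$ be a number field.
\begin{enumerate}
\item[\rm(1)] Let $A$ be an abelian variety over $k$ with good reduction outside $2$, such that $[k(A[2]):k]$ is a power of $2$.
Then $k(A[2^\infty])\subset\Omega_2$.
\item[\rm(2)] Let $C$ be a hyperbolic curve over $k$ with good reduction outside $2$, such that $G_k$ acts on
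$H^1(C_{\Qb},\F_2)$ through a $2$-group. Then the field cut out by the outer action of $G_k$ on the pro-$2$ fundamental group of
$C_{\Qb}$ is $\Lambda_2$. In particular it does not depend on $C$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $L$ be the field in question. It is unramified over $k$ at the primes not dividing $2$, by good reduction.
It is a pro-$2$ extension of $k$, because the automorphisms of a finitely generated pro-$2$ group which are trivial on its Frattini
quotient form a pro-$2$ group. As $k\subset\Lambda_2$, the Galois closure of $L$ over $\Q$ is pro-$2$ and unramified at the odd primes.
Hence $L\subset\Lambda_2=\Omega_2$, which proves (1).

In case (2), a theorem of Hoshi and Mochizuki \cite[Theorem C]{HoM} says that the kernel of the pro-$2$ outer action of $G_k$ attached to
any hyperbolic curve over $k$ is contained in $\Ker\,\rho_2$. Hence also $L\supset\Omega_2=\Lambda_2$.
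\end{proof}

For elliptic curves over $\Q$, part (1) is the theorem of Rasmussen \cite{Ra}.

\begin{rem}
For $\ell\geq5$, Theorem \ref{kummer-thm} and Proposition \ref{root-prop} still show that $\Gal(\Omega_\ell/\Q(\mu_\ell))$ acts
transitively on $P(\zeta)$ for a primitive $\ell$-th root of unity $\zeta$.
However, $\Gal(\Lambda_\ell/\Q(\mu_\ell))$ then needs at least $(\ell+1)/2$ generators, so Proposition \ref{crit-prop} (2) does not apply.
In particular, we prove nothing about \eqref{question} for irregular primes.
\end{rem}

\end{document}
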